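\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\rulebox}[1]{\par\smallskip\noindent\fbox{\begin{minipage}{0.97\textwidth}#1\end{minipage}}\par\smallskip}

\title{Stochastic makespan minimization on any number of machines\\ through policy stratification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
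\maketitle

\begin{abstract}
We consider the problem of scheduling $n$ jobs with independent random processing times on $m$ identical machines so as to minimize the expected makespan, measured against an optimal adaptive policy. With $m$ part of the input, the best known guarantee has been the factor $2-1/m$ of Graham's list scheduling from 1966. We give a deterministic PTAS for all instances in which the longest and the shortest possible processing time of each job are within a constant factor. The number of distinct distributions and the range of sizes across jobs are unrestricted, and no extra machines are used. The scheme extends policy stratification, introduced by Antoniadis, Hoeksma, Schewior and Uetz for total completion time, from time points to machine counts. A change of measure lets a policy stay ahead of the optimal one by a small fraction of a standard deviation. This lead pays for restricting all decisions to a tree of constant size, which we find by dynamic programming. For arbitrary distributions we do not obtain a scheme, but we break the factor $2$: we give a randomized polynomial-time $(2-c)$-approximation for a small absolute constant $c>0$.
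\end{abstract}

\tableofcontents

\section{Introduction, Related Work, and Results}

Scheduling $n$ non-preemptive jobs on $m$ identical machines so that the last job finishes as early as possible is one of the oldest problems in approximation algorithms. Graham~\cite{G66} proved that \emph{list scheduling}, which starts the next job of a fixed list whenever a machine is free, is within a factor $2-1/m$ of the optimum. When processing times are known, the problem is strongly NP-hard and has a polynomial-time approximation scheme (PTAS)~\cite{HS87}. When nothing is known about them, no deterministic algorithm improves on list scheduling~\cite{SWW95}. We study the intermediate case in which their distributions are known, and ask whether this knowledge can be exploited in polynomial time.

\paragraph{Stochastic scheduling.}
Each job $j$ has a random processing time $X_j\ge0$. The $X_j$ are independent, and the value of $X_j$ is learned when $j$ completes. A solution is a \emph{non-anticipatory policy}~\cite{MRW84}. At any time it may start jobs on free machines or wait, based on what it has observed so far. The objective is the expected makespan $\E[C_{\max}]$, and $\OPT$ denotes its infimum over all policies. The problem is written $P||\E[C_{\max}]$.

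\paragraph{Optimal policies and obstacles.}
Optimal policies are known only in special cases. Scheduling the longest expected processing time first is optimal for exponential distributions~\cite{BDF81}, and a two-point model on two machines is solved in~\cite{BBCP97}. In general, that rule is asymptotically no better than an arbitrary list. To see this, take $m^2$ jobs of size $1/m$, and $m^2$ jobs that have size $1$ with probability $m^{-3/2}$ and size $0$ otherwise. The rule has expected makespan $2-o(1)$, and the reverse order achieves $1+o(1)$.

The usual rounding techniques also fail. Take $m$ jobs of size $1$ or $2$ with equal probability, and $m/2$ jobs of size $1$. Makespan $2$ is possible exactly if at most $m/2$ jobs have size $2$, so $\OPT$ tends to $5/2$. Changing the probabilities by $\omega(1/\sqrt m)$, or adding $\omega(\sqrt m)$ machines, can bring it down to $2+o(1)$. A scheme can therefore neither round the distributions to constantly many types nor ignore a small fraction of the machines.

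\paragraph{Approximation and earlier work.}
Graham's analysis holds for each realization, so list scheduling is a $(2-1/m)$-approximation for $P||\E[C_{\max}]$; see~\cite{GKNS21,SS21}. We know of no better polynomial-time guarantee, even if each $X_j$ varies by a factor of at most $2$. Research on the expected makespan has mostly treated other questions. Fixed assignments of jobs to machines can be approximated relative to the best fixed assignment~\cite{KRT00,GKNS21,DKLN20}, but they can be worse than $\OPT$ by a factor $\Omega(\log m/\log\log m)$~\cite{GKNS21}. Restricted forms of adaptivity are studied in~\cite{SS21,AGIOS26}, and adaptive assignment to non-identical machines in~\cite{EGMMZ}.

For total completion time, Antoniadis, Hoeksma, Schewior and Uetz~\cite{AHSU25} gave a PTAS for Bernoulli jobs with constantly many sizes, and Hwang~\cite{H26} gave a quasi-polynomial scheme for arbitrary sizes. The outcome of a Bernoulli job is known once it starts, and jobs of equal size can be put in a canonical order. We have neither property. Approximation schemes are also known for adaptive problems with a single knapsack or a state space of constant size~\cite{BGK11,LY13,FLX18}, but they do not track the state of $m$ machines.

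\paragraph{Overview of model and main results.}
Each $X_j$ has finite support and is given explicitly by rational values and probabilities. Let $\underline x_j$ and $\overline x_j$ be its smallest and largest value, and put
\[
W=\sum\nolimits_jX_j,\qquad X_{\max}=\max\nolimits_jX_j,\qquad \Lambda=\max\{\E[W]/m,\ \E[X_{\max}]\}\le\OPT .
\]
An instance has \emph{spread at most $\Delta$} if $\min\{\overline x_j,\Lambda\}\le\Delta\,\underline x_j$ for every job $j$. This holds if $\overline x_j\le\Delta\,\underline x_j$ for all $j$. It also permits arbitrary upper tails for jobs that always take time at least $\Lambda/\Delta$.

\begin{theorem}\label{thm:ptas}
For all fixed $\Delta\ge1$ and $\eps>0$, there is a deterministic polynomial-time policy with expected makespan at most $(1+\eps)\OPT$ on all instances of spread at most $\Delta$. The number of machines is part of the input.
\end{theorem}

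The case $\Delta=1$ contains the deterministic problem, so there is no fully polynomial scheme unless P${}={}$NP. Our second result makes no assumption on the distributions.

\begin{theorem}\label{thm:general}
There is an absolute constant $c>0$ and a randomized polynomial-time algorithm that, for every instance of $P||\E[C_{\max}]$, computes a list for which list scheduling has expected makespan at most $(2-c)\OPT$.
\end{theorem}

The exponent of the running time in Theorem~\ref{thm:ptas} is enormous, and our value of $c$ is tiny. Whether there is a PTAS for unbounded spread remains open.

\paragraph{Overview of methodological contribution.}
The idea we take from~\cite{AHSU25} is to replace an optimal policy by a \emph{stratified} one that has few options, and to optimize over those options by dynamic programming. The stratified policy can imitate the optimal one because it stays slightly \emph{ahead} of it. In~\cite{AHSU25} the options are start times, and the lead is processed volume.

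For us, stratifying time is the easy step, and leaves constantly many rounds. The hard step is to coarsen the number of busy machines, which the example above shows to be critical. We obtain the necessary lead by pretending that a few completed jobs are still running. If their number is a small fraction of a standard deviation, the simulated optimal policy can hardly tell the difference. We may then round each count on the scale of its own standard deviation, so that a set of jobs has only constantly many relevant outcomes.

Two further tools are borrowed. We compare sets of running jobs in the nested distance of Pflug and Pichler~\cite{PP12}, and estimate it from sampled scenario trees, as is common in multistage stochastic programming (see~\cite{PP26}). Following Li and Deshpande~\cite{LD11}, we expand expectations into exponentials that factorize over jobs. Combining the two yields a multiplicative signature of constant dimension that also records \emph{when} information is revealed. Theorem~\ref{thm:general} has a separate proof, based on a time-indexed linear program in the spirit of~\cite{SSU16}.

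\paragraph{Organization.}
Section~\ref{sec:prelim} defines an auxiliary problem with constantly many rounds. Section~\ref{sec:structure} proves the structural theorem for it, and Section~\ref{sec:dp} gives the algorithm. Section~\ref{sec:time} derives Theorem~\ref{thm:ptas}, and Section~\ref{sec:general} proves Theorem~\ref{thm:general}. Two proofs are deferred to Appendix~\ref{app}.

\section{Notation and Preliminaries}\label{sec:prelim}

We assume $n>m$ and $\Lambda>0$, as the problem is trivial otherwise. The start time of job $j$ is $S_j$. A policy runs in polynomial time if each decision can be computed in polynomial time from the instance and the observations.

\begin{fact}\label{fact:list}
List scheduling starts each job $j$ by time $(W-X_j)/m$. Hence its makespan is at most $W/m+(1-1/m)X_{\max}$, and $\OPT\le2\Lambda$. Its start times are non-decreasing in the processing times, and increasing one processing time by $x$ delays no start by more than $x$.
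\end{fact}

The first part is Graham's bound. The second follows by induction along the list, comparing the sorted vectors of machine loads.

\paragraph{Scheduling in rounds.}
In the \emph{round problem} with parameter $K$, each job has an independent random \emph{duration} $p_j\in\{1,\dots,K+1\}$. In each round $r=0,\dots,K$, a \emph{round policy} starts a set $B_r$ of unstarted jobs, called a \emph{batch}. The last batch $B_K$ consists of all remaining jobs. In round $t$ the policy knows $\min\{p_j,t-r+1\}$ for each $j\in B_r$ with $r<t$. That is, it knows which jobs have completed, and when. The \emph{profile} $Y(B)$ of a batch is the vector
\[
Y_a(B)=|\{j\in B: p_j>a\}|,\qquad a=0,\dots,K .
\]
The cost is $\Psi(Y(B_0),\dots,Y(B_K))$. Here $\Psi$ is a given function from integer vectors to $[0,1]$ that is non-decreasing in every coordinate and computable in polynomial time. Machine capacities will be encoded in $\Psi$. Let $\opt$ be the least expected cost. The next two sections prove the following.

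\begin{theorem}\label{thm:rounds}
For all fixed $K$ and $\eps>0$, there is a deterministic polynomial-time round policy with expected cost at most $\opt+\eps$.
\end{theorem}

\section{Structural Theorem for Scheduling in Rounds}\label{sec:structure}

Put $d=K+1$ and fix $\eta\le1/(4d)$ with $1/\eta$ an integer. In this section and the next, a \emph{constant} depends only on $K$ and $\eta$. Let $\mu_a(B)$ and $\sigma_a(B)$ be the mean and standard deviation of $Y_a(B)$, and define the \emph{width}
\[
u_a(B)=\max\{1,\lfloor\eta^2\sigma_a(B)\rfloor\}.
\]

\paragraph{Overview.}
We transform an optimal round policy $\Pi^*$ in three phases. Phase~1 creates a lead of $2(u_a-1)$ jobs in coordinate $a$ of each batch. Phase~2 spends the lead on rounding profiles to a grid of width $u_a$. Coordinates with a small variance have $u_a=1$, so they need no lead and are not rounded. Phase~3 shows that a constant number of options per round then suffices.

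\subsection{Phase 1: Getting ahead}

\rulebox{\textbf{Policy $\Pi^1$:} Run $\Pi^*$, but report virtual durations $p'_j\ge p_j$ to it. When it starts a batch $B$, let $I=\{a:u_a(B)\ge2\}$ and $\pi_{ja}=\Pr[p_j>a]$. For $a\in I$ let $\theta_a=\eta/\sigma_a(B)$. Independently of everything else, each $j\in B$ receives at most one \emph{mark}, which is $a\in I$ with probability $\theta_a\pi_{ja}$. If $j$ has mark $a$ and $p_j\le a$, draw $p'_j$ from the law of $p_j$ conditioned on exceeding $a$. Otherwise let $p'_j=p_j$.}

For $a\in I$ we have $\sigma_a\ge2/\eta^2$, so the marking probabilities sum to less than $1$. The policy is non-anticipatory: a running job is also running virtually, and $p'_j$ can be generated when $j$ completes. Let $Y'(B)$ be the profile of the virtual durations.

\begin{lemma}\label{lem:ahead}
Under $\Pi^1$ we have $\E[\Psi(Y'(B_0),\dots,Y'(B_K))]\le\opt+d^2\eta$. With probability at least $1-2d^2\eta$, we also have $Y'_a(B_r)\ge Y_a(B_r)+2(u_a(B_r)-1)$ for all $r$ and $a$.
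\end{lemma}

\begin{proof}
Fix a batch $B$ and the history before its start. Given mark $a$, the law of $p'_j$ is that of $p_j$ conditioned on $p_j>a$. Hence
\[
\Pr[p'_j=k]=\Pr[p_j=k]\Bigl(1+\sum_{a\in I}\theta_a(\one[k>a]-\pi_{ja})\Bigr).
\]
By Cauchy--Schwarz, the $\chi^2$-divergence of this law from that of $p_j$ is at most $d\sum_{a\in I}\theta_a^2\pi_{ja}(1-\pi_{ja})$. It bounds the Kullback--Leibler divergence, which is additive over independent jobs. Since $\sum_{j\in B}\pi_{ja}(1-\pi_{ja})=\sigma_a^2$, the batch contributes at most $d^2\eta^2$. By the chain rule over the $d$ batches, the divergence of the virtual run from a true run of $\Pi^*$ is at most $d^3\eta^2$. Pinsker's inequality bounds their total variation distance by $d^2\eta$, which proves the first claim.

The second claim is trivial for $a\notin I$. For $a\in I$, the difference $Y'_a-Y_a$ is at least the number of jobs with mark $a$ and $p_j\le a$. This is a sum of independent indicators with mean $\theta_a\sigma_a^2=\eta\sigma_a$. By Chebyshev's inequality, it is below $\eta\sigma_a/2$ with probability at most $4/(\eta\sigma_a)\le2\eta$. Finally, $2(u_a-1)\le2\eta^2\sigma_a\le\eta\sigma_a/2$. A union bound over $r$ and $a$ finishes the proof.
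\end{proof}

\subsection{Phase 2: Rounding the profiles}

A \emph{frame} is a pair $(u,o)\in\{1,\dots,n\}^d\times\{0,\dots,n\}^d$. It \emph{fits} a batch $B$ if
\begin{equation}\label{eq:fit}
\sigma_a(B)\le3u_a/\eta^2\quad\text{and}\quad|\mu_a(B)-u_ao_a|\le2u_a\qquad\text{for all }a .
\end{equation}
The \emph{canonical frame} of $B$ has $u_a=u_a(B)$ and $o_a=\lfloor\mu_a(B)/u_a\rfloor$. It satisfies \eqref{eq:fit} with the factors $2$ and $1$ in place of $3$ and $2$. So it still fits if each $\mu_a$ and each $\sigma_a^2$ changes by at most $1$. Let $R=3\eta^{-3}+3$ and $M=2R+1$.

\rulebox{\textbf{Rounded profile $\widehat Y$:} For a batch with frame $(u,o)$, draw independent uniform offsets $\omega_a\in\{0,\dots,u_a-1\}$, which the policy does not see. The \emph{code} of the batch is $Z\in\mathbb Z_M^d$ with $Z_a=\lfloor(Y_a+\omega_a)/u_a\rfloor\bmod M$. Let $z_a$ be the integer in $[o_a-R,o_a+R]$ congruent to $Z_a$, and put $\widehat Y_a=u_az_a+u_a-1$.}

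From now on a policy attaches a fitting frame to each batch when starting it. Its \emph{rounded cost} is the expectation of $\Psi$ applied to the rounded profiles. Let $\widehat\opt$ be the least rounded cost of a policy that uses canonical frames.

\begin{lemma}\label{lem:round}
The expected cost of a policy exceeds its rounded cost by at most $d^2\eta$. Moreover, $\widehat\opt\le\opt+4d^2\eta$.
\end{lemma}

\begin{proof}
By \eqref{eq:fit} and Chebyshev's inequality, $|Y_a-\mu_a|\le3u_a\eta^{-3}$ with probability at least $1-\eta$. In that case $\lfloor(Y_a+\omega_a)/u_a\rfloor$ is within $R$ of $o_a$, so it equals $z_a$, and
\[
Y_a\le\widehat Y_a\le Y_a+2(u_a-1).
\]
This holds for all batches and coordinates with probability at least $1-d^2\eta$. As $\Psi$ is monotone with values in $[0,1]$, the left inequality gives the first claim. For the second, run $\Pi^1$ with canonical frames. By the right inequality and Lemma~\ref{lem:ahead}, all batches satisfy $\widehat Y\le Y'$ with probability at least $1-3d^2\eta$. So the rounded cost of $\Pi^1$ is at most $\opt+4d^2\eta$.
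\end{proof}

\subsection{Phase 3: Stratifying the decisions}

Given the frames, the rounded cost depends only on the codes. A policy therefore needs to know only what it currently believes about the codes, and how it expects these beliefs to develop. We formalize this with nested distributions~\cite{PP12}.

Let $\cX_{K+1}=\mathbb Z_M^d$, with distance $1$ between distinct points. For $t\le K$, let $\cX_t$ be the set of finitely supported probability measures on $\cX_{t+1}$, with the Wasserstein distance
\[
\dist(\xi,\xi')=\min\{\E[\dist(\zeta,\zeta')]:\zeta\sim\xi,\ \zeta'\sim\xi'\}.
\]
All these spaces have diameter at most $1$. The expectations of a $1$-Lipschitz function under $\xi$ and $\xi'$ differ by at most $\dist(\xi,\xi')$. For every $\rho>0$, the space $\cX_t$ has a computable $\rho$-net whose size depends only on $K$, $M$ and $\rho$. To obtain it, move all mass to a $\rho/2$-net of $\cX_{t+1}$ and round the probabilities. On products of these spaces we use the sum of the distances.

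\begin{definition}[Forecast and type]
Consider a framed batch started in round $r$, and let $\xi_{K+1}=Z$ be its code. For $t=K,\dots,r$, its \emph{forecast} $\xi_t\in\cX_t$ is the conditional law of $\xi_{t+1}$ given the observations of this batch in round $t$. The first forecast $\xi_r$ is deterministic. We call it the \emph{type} of the batch.
\end{definition}

Let $h=(B_0,\dots,B_{t-1})$ be the framed batches started before round $t$, and let $\bxi\in(\cX_t)^t$. For $t=K+1$, let $V_{K+1}(h,\bxi)$ be the value of $\Psi$ on the rounded profiles given by the codes $\bxi$. For $t\le K$, define
\begin{equation}\label{eq:bellman}
Q_t(h,B,\bxi)=\E\bigl[V_{t+1}((h,B),\boldsymbol\zeta)\bigr],\qquad V_t(h,\bxi)=\min_BQ_t(h,B,\bxi).
\end{equation}
Here $B$ ranges over the batches allowed in round $t$, with canonical frames. The $t+1$ entries of $\boldsymbol\zeta$ are independent, and their laws are the entries of $\bxi$ followed by the type of $B$.

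Conditioned on all observations up to round $t$, the started batches are independent. Each has its conditional law given its own observations, and the unstarted jobs have their original laws. Backward induction thus shows that $V_t(h,\bxi)$ is the least conditional rounded cost when the current forecasts are $\bxi$. In particular, $V_0=\widehat\opt$. Backward induction also shows that
\begin{equation}\label{eq:lip}
Q_t\text{ and }V_t\text{ are $1$-Lipschitz in }\bxi,\text{ and }Q_t\text{ is $1$-Lipschitz in the type of }B .
\end{equation}
Indeed, $V_{K+1}$ has values in $[0,1]$, and the property is preserved by expectations and minima.

Let $\mathcal T$ be the rooted tree with levels $0,\dots,K$ in which each node of level $t-1$ has one child for each point of a fixed $\eta$-net of $(\cX_t)^t$. This tree has constant size.

\begin{definition}[Menu and stratified policy]
A \emph{menu} $\cM$ labels each node of $\mathcal T$ with a batch and a fitting frame, so that the batches on every root--leaf path partition the jobs. A policy is \emph{stratified} with respect to $\cM$ if it walks from the root to a leaf, choosing its path adaptively, and in round $t$ starts the batch of its level-$t$ node. The least rounded cost of such a policy is denoted by $\val(\cM)$.
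\end{definition}

We can compute $\val(\cM)$ by \eqref{eq:bellman}, taking each minimum only over the children of the current node. This \emph{menu recursion} depends on $\cM$ only through the frames and types, and it also satisfies \eqref{eq:lip}. By induction over the $d$ levels, we get the following.

\begin{fact}\label{fact:stable}
If each type in the menu recursion is replaced by a point at distance at most $\rho$, then every value of the recursion changes by at most $d\rho$.
\end{fact}

\subsection{Putting all phases together}

\begin{theorem}\label{thm:structure}
There is a menu $\cM^*$ with canonical frames and $\val(\cM^*)\le\opt+6d^2\eta$.
\end{theorem}

\begin{proof}
Label the root with a minimizer of $Q_0$. Proceeding downwards, label the level-$t$ node that has ancestors $h$ and net point $\nu$ with a minimizer $B_\nu$ of $Q_t(h,\cdot,\nu)$. Consider the stratified policy that always moves to a child whose net point $\nu$ is within $\eta$ of the current forecasts $\bxi$. By \eqref{eq:lip},
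\[
Q_t(h,B_\nu,\bxi)\le Q_t(h,B_\nu,\nu)+\eta=V_t(h,\nu)+\eta\le V_t(h,\bxi)+2\eta .
\]
So the expectation of $V_t$ along its run grows by at most $2\eta$ per round. Its rounded cost is therefore at most $\widehat\opt+2d\eta$, and Lemma~\ref{lem:round} completes the proof.
\end{proof}

\section{Dynamic Programming Algorithm}\label{sec:dp}

There are exponentially many menus, but by Fact~\ref{fact:stable} it suffices to match the types of $\cM^*$ approximately. We first show that a forecast is essentially determined by constantly many products over the jobs.

\begin{lemma}\label{lem:signature}
There are constants $k_0$ and $\beta\in(0,1]$ with the following property. Fix rounds $r\le t\le K$ and widths $u$. To each job $j$ started in round $r$, together with its observation in round $t$, one can assign a vector $\chi_j\in\mathbb C^{k_0}$ with entries of modulus at most $1$, computable to any polynomial precision. Call the coordinatewise product $\chi(B)=\prod_{j\in B}\chi_j$ the \emph{signature} of a batch $B$. There is an algorithm that, given only $t$ and a vector within $\beta$ of $\chi(B)$ in the maximum norm, returns a point within $\eta$ of the forecast $\xi_t$ of $B$.
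\end{lemma}

\begin{proof}
\emph{A scenario tree.} Take a $b$-ary tree with levels $t,\dots,K+1$, whose root carries the present observations of $B$. Each child of a node at level $s<K$ carries a sample of the observations in round $s+1$, drawn conditionally on those of its parent and independently of its siblings. In the same way, each leaf $\ell$ carries a sample of all durations $p_j^\ell$, as well as fresh offsets. So it has a profile $Y^\ell$ and a code $Z^\ell$. Every node $v$ has a true forecast $\xi_v$, and given $v$, the forecasts of its children are independent with law $\xi_v$.

Define $\hat\xi_\ell=Z^\ell$ at the leaves. At an inner node $v$, let $\hat\xi_v$ be the empirical distribution of the children's values $\hat\xi_w$. For any law on a space of diameter at most $1$ with a $\rho$-net of size $k$, the empirical distribution of $b$ samples is at expected distance at most $2\rho+\sqrt{k/b}$. This follows by moving both measures to the net and bounding their total variation distance. Thus $\E[\dist(\hat\xi_v,\xi_v)]$ exceeds the corresponding quantity for a child by at most $2\rho+\sqrt{k/b}$. For a sufficiently large constant $b$, the estimate $\hat\xi$ at the root satisfies $\E[\dist(\hat\xi,\xi_t)]\le\eta/20$, and hence
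\begin{equation}\label{eq:est}
\Pr[\dist(\hat\xi,\xi_t)\le\eta/3]\ge0.85 .
\end{equation}

\emph{Decoding.} The estimate $\hat\xi$ is a function of the array $(Z^\ell)_\ell$, which has constantly many possible values. Suppose we know the law of this array up to $\ell_1$-error $0.1$. Return a possible value $\nu$ of $\hat\xi$ for which the event $\dist(\hat\xi,\nu)\le2\eta/3$ has estimated probability at least $1/2$. By \eqref{eq:est}, such a value exists. The event has true probability at least $0.4$, so it intersects the event in \eqref{eq:est}. Therefore $\dist(\nu,\xi_t)\le\eta$.

\emph{The law of the array.} Let $\varphi(x)=\sum_{k\in\mathbb Z}\max\{0,1-|x-kM|\}$, a continuous function of period $M$. Given $Y_a$, the random offset makes $Z_a=z$ with probability $\varphi(Y_a/u_a-z)$. Hence
\[
\Pr[Z^\ell_a=z^\ell_a\text{ for all }\ell,a]=\E\Bigl[\prod_{\ell,a}\varphi(Y^\ell_a/u_a-z^\ell_a)\Bigr].
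\]
Approximate $\varphi$ uniformly by a trigonometric polynomial, say a Fej\'er mean. Up to an arbitrarily small constant error, each such probability is then a fixed linear combination of the numbers
\[
\E\exp\Bigl(\frac{2\pi i}{M}\sum_{\ell,a}\frac{k_{\ell a}}{u_a}Y_a^\ell\Bigr)
=\prod_{j\in B}\E\exp\Bigl(\frac{2\pi i}{M}\sum_{\ell,a}\frac{k_{\ell a}}{u_a}\one[p_j^\ell>a]\Bigr),
\]
where $k$ ranges over a constant set of integer vectors. The equality holds because the families $(p^\ell_j)_\ell$ of different jobs are independent. Let $\chi_j$ consist of the factors on the right. Each is a sum of constantly many explicit terms. The linear combinations do not depend on $B$ or $u$, so a sufficiently small constant $\beta$ yields the law of the array up to $\ell_1$-error $0.1$.
\end{proof}

\begin{lemma}\label{lem:dp}
In polynomial time one can compute a list of menus, one of which has value at most $\opt+8d^2\eta$.
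\end{lemma}

\begin{proof}
Enumerate the polynomially many ways to give each node of $\mathcal T$ a frame. Choosing the batches means assigning each job to a set of nodes that meets every root--leaf path exactly once. There are constantly many such sets.

For each node at level $r$, take the vectors $\chi_j$ of Lemma~\ref{lem:signature} with $t=r$ and with the widths of that node. Replace their entries by rational ones of modulus at most $1$, with error at most $\beta/(4n)$. This changes any signature by at most $\beta/4$. The \emph{state} of a partial assignment lists, for each node, this approximate signature and the numbers $\mu_a$ and $\sigma_a^2$ of its current batch. The state has constant dimension, and its entries have modulus at most $n$. Assigning one more job multiplies some entries by numbers of modulus at most $1$ and adds fixed numbers to others. So it does not increase distances between states in the maximum norm.

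Partition the state space into polynomially many cells of diameter at most $\beta/(4n)$. Process the jobs one by one. Extend each stored assignment in every possible way, and keep one assignment per cell. By induction, every complete assignment has a stored one whose state is within $\beta/4$ of its own. Output all stored complete assignments whose frames fit.

Now consider the frames of $\cM^*$, and the stored assignment $\cM$ close to $\cM^*$. The frames fit $\cM$, because they are canonical for $\cM^*$ and the means and variances differ by at most $1$. At each node, the stored signature is within $\beta$ of the true signatures in both menus. By Lemma~\ref{lem:signature}, the two types are within $2\eta$. Fact~\ref{fact:stable} gives $\val(\cM)\le\val(\cM^*)+2d\eta$, and Theorem~\ref{thm:structure} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rounds}]
For each listed menu, compute all types up to distance $\eta$ by Lemma~\ref{lem:signature}, and evaluate the menu recursion with these points. They have supports of constant size, so this takes constantly many evaluations of $\Psi$. By Fact~\ref{fact:stable} the error is at most $d\eta$. The menu $\cM$ with the best estimate therefore has $\val(\cM)\le\opt+10d^2\eta$.

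In each round, compute the current forecasts up to distance $\eta$ each, again by Lemma~\ref{lem:signature}. Move to the child with the smallest estimated $Q$-value in the menu recursion. By \eqref{eq:lip} and Fact~\ref{fact:stable}, these estimates have error at most $2d\eta$, so we lose at most $4d\eta$ per round. The rounded cost is thus at most $\opt+14d^2\eta$. By Lemma~\ref{lem:round} the expected cost is at most $\opt+15d^2\eta$. Choose $\eta\le\eps/(15d^2)$.
\end{proof}

\section{From Rounds to Continuous Time}\label{sec:time}

Scale the instance so that $\Lambda=1$, and hence $1\le\OPT\le2$. Assume that $\Delta$ and $1/\eps\ge10$ are integers. In this section $O(\cdot)$ hides absolute constants.

\paragraph{Job classes.}
Let $\lambda_0=\eps/\Delta$ and $\lambda_{i+1}=\eps^2\lambda_i/\Delta$. For some $0\le i<1/\eps$, the jobs with $\lambda_{i+1}\le\underline x_j<\lambda_i$ have total expected processing time at most $\eps m$. Call these jobs \emph{medium}. Call $j$ \emph{big} if $\underline x_j\ge\lambda_i$, and \emph{tiny} if $\underline x_j<\lambda_{i+1}$. Put $\delta=\eps\lambda_i$. By the bound on the spread, medium jobs never take longer than $\eps$, and tiny jobs never take longer than $\eps\delta$. Let $W_{\rm tiny}$ be the total processing time of the tiny jobs, and let $w=\E[W_{\rm tiny}]/m$. The variance of $W_{\rm tiny}/m$ is at most $\eps\delta\le\eps^2$, so
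\begin{equation}\label{eq:tiny}
\E|W_{\rm tiny}/m-w|\le\eps .
\end{equation}

\paragraph{Horizon.}
Since $\E[X_{\max}]\le1$, there is $1\le k\le1/\eps$ such that $T'=\eps^{-2k}$ and $T=T'/\eps^2$ satisfy
\begin{equation}\label{eq:horizon}
\int_{T'}^{T}\Pr[X_{\max}>t]\,dt\le\eps .
\end{equation}
Let $K=T/\delta$, an integer bounded in terms of $\eps$ and $\Delta$.

\paragraph{The round problem.}
We schedule the big jobs in rounds, with durations $p_j=\min\{\lceil X_j/\delta\rceil,K+1\}$. The \emph{load} of round $s$ is $L_s=\sum_{r\le s}Y_{s-r}(B_r)$, where negative arguments are read as $0$. Let $e$ be the least integer $e\ge0$ with $L_s=0$ for all $s\ge e$. Define $\Phi=T$ if $L_K>0$ or some $L_s>m$. Otherwise define
\[
\Phi=\min\Bigl\{T,\ \max\Bigl\{\delta e,\ w+\frac\delta m\sum\nolimits_sL_s\Bigr\}\Bigr\}.
\]
Then $\Psi=\Phi/T$ is a valid cost function.

The next lemma stratifies time. As in~\cite{AHSU25,H26}, stretching the schedule gives the simulating policy the information it needs.

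\begin{lemma}\label{lem:simulate}
For every scheduling policy $\Pi$ with makespan $C$ and $\E[C]\le3$, some round policy has $\E[\Phi]\le\E[\min\{C,T\}]+O(\eps)$.
\end{lemma}

\begin{proof}
A big job has $\lceil X_j/\delta\rceil\le(1+\eps)X_j/\delta$. So whenever $\Pi$ completes it by time $t$, we have
\begin{equation}\label{eq:stretch}
\lceil(1+\eps)S_j/\delta\rceil+\lceil X_j/\delta\rceil\le\lceil(1+\eps)t/\delta\rceil .
\end{equation}
The round policy simulates $\Pi$ and starts each big job in round $\min\{K,\lceil(1+\eps)S_j/\delta\rceil\}$. It samples the processing times of the other jobs itself. When a big job completes, it samples $X_j$ conditionally on $p_j$. In round $r<K$ it must simulate $\Pi$ up to time $r\delta/(1+\eps)$. By \eqref{eq:stretch}, every big job that $\Pi$ completes by then has completed by round $r$. The simulation is therefore non-anticipatory.

Suppose $(1+\eps)C\le T$. By \eqref{eq:stretch}, jobs that share a machine under $\Pi$ occupy disjoint rounds, so all $L_s\le m$. Also $L_K=0$ and $\delta e\le(1+\eps)C+\delta$. Finally, $\delta\sum_sL_s+W_{\rm tiny}\le(1+\eps)W\le(1+\eps)mC$. Since $\Phi\le T$ always holds, we obtain for every value of $C$ that
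\[
\Phi\le(1+\eps)\min\{C,T\}+\delta+|W_{\rm tiny}/m-w| .
\]
Take expectations and use \eqref{eq:tiny}.
\end{proof}

Conversely, a round policy is executed as follows.

\rulebox{\textbf{Execution:} List-schedule the medium jobs and wait until all of them have completed. Then run rounds of length $(1+\eps)\delta$. A big job $j\in B_r$ starts at the beginning of round $r$ and reserves its machine for $p_j$ rounds. An unreserved machine starts tiny jobs one after another during the first $\delta$ time units of a round. At the beginning of round $K$, or of an earlier round $r$ that would have $L_r>m$, drop all reservations and switch to list scheduling of all unstarted jobs.}

\begin{lemma}\label{lem:execute}
If $\E[\Phi]=O(1)$, then the execution has expected makespan at most $\E[\Phi]+\E[(X_{\max}-T)^+]+O(\eps)$.
\end{lemma}

The proof is in Appendix~\ref{app}.

\begin{proof}[Proof of Theorem~\ref{thm:ptas}]
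Apply Theorem~\ref{thm:rounds} with accuracy $\eps/T$ and execute the resulting round policy. Let $C$ be the makespan of a policy with $\E[C]\le\OPT+\eps$. By Lemmas~\ref{lem:simulate} and~\ref{lem:execute}, our expected makespan is at most
\[
\E[\min\{C,T\}]+\E[(X_{\max}-T)^+]+O(\eps)\le\E[C]+O(\eps),
\]
because $X_{\max}\le C$. As $\OPT\ge1$, rescaling $\eps$ proves the theorem.
\end{proof}

\section{Unbounding the Spread}\label{sec:general}

We now allow arbitrary distributions. Graham's bound can be nearly tight only if the optimal policy starts all long jobs almost immediately. We show that, in this case, one can compute a list that starts them early with constant probability.

Fix thresholds $0<\theta<\ell$. A job \emph{blocks} if $X_j>\theta$, and it is \emph{long} if $X_j>\ell$. Let $q_j$ and $r_j\le q_j$ be the probabilities of these events. For a set $J$ of jobs, write $q(J)$ and $r(J)$ for their sums, and $N(J)$ for the number of blocking jobs in $J$. Put $\rho=10^{-7}$ and $\kappa=\rho/200$.

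\begin{theorem}\label{thm:early}
Given $\theta$ and $\ell$, one can sample a list in polynomial time with the following property. If some policy $\Pi$ starts all long jobs by time $\theta$ with probability at least $1-\kappa$, then list scheduling starts all long jobs by time $4\cdot10^7\,\theta$ with probability at least $0.45$.
\end{theorem}

We assume that $\Pi$ exists. If a step of the construction fails, the algorithm returns an arbitrary list. We need a standard martingale bound, proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:mart}
Suppose that whenever a policy starts a job $j$, an event concerning only $X_j$ is designated as a function of the past. Let $N$ be the number of designated events that occur, and let $\nu$ be the sum of their probabilities. Then $\Pr[N<\nu/2-5]<0.01$, $\E[(\nu-2N)^+]\le2$ and $\E[(N-2\nu)^+]\le2$.
\end{lemma}

\subsection{Phase 1: Setting jobs aside}

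Sort the jobs by non-decreasing $r_j/q_j$, reading $0/0$ as $0$. Let $J_0$ be the longest prefix with $r(J_0)\le0.02$, and let $J_1$ be the rest. If $J_1$ is empty, then with probability at least $0.98$ no job is long, and any list works. Otherwise let $1/H>0$ be the ratio of the first job of $J_1$. Then $q_j\le Hr_j$ on $J_1$, $q_j\ge Hr_j$ on $J_0$, and $r(J_0)>0.02-1/H$.

Let $F=m-N(J_1)$, and let $f$ be a median of $F+1$, which we compute by convolution. Let $A$ be the set of jobs that $\Pi$ starts by time $\theta$, and let $U$ be its complement.

\begin{lemma}\label{lem:aside}
We have $\Pr[r(U)\le\rho]\ge0.99$ and $f\ge\max\{1,\rho H\}$.
\end{lemma}

\begin{proof}
Given the history up to time $\theta$, the jobs in $U$ have their original laws. Hence $\E[1-e^{-r(U)}]\le\kappa$, and the first claim follows from $1-e^{-\rho}\ge\rho/2$.

All blocking jobs of $A$ are running at time $\theta$. So $N(A)\le m$, and $F\ge N(A\cap J_0)-N(U\cap J_1)$. If $r(U)\le\rho$, then $q(U\cap J_1)\le\rho H$. By Markov's inequality and Lemma~\ref{lem:mart}, with probability at least $0.97$ we thus have
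\[
r(U)\le\rho,\qquad N(U\cap J_1)\le100\rho H,\qquad N(A\cap J_0)\ge q(A\cap J_0)/2-5 .
\]
Assume these hold. If $H\le10^4$, then $N(U\cap J_1)=0$, so $F\ge0$, and also $\rho H\le1$. If $H>10^4$, then $q(A\cap J_0)\ge H(r(J_0)-\rho)\ge H/100$, so $F\ge H/200-5-100\rho H\ge\rho H$. In both cases $F+1\ge\max\{1,\rho H\}$, and so the median satisfies the same bound.
\end{proof}

\subsection{Phase 2: Assigning time slots}

Let $h=\theta/n$. Put $y_j=\lfloor X_j/h\rfloor$ if $j$ does not block, and $y_j=0$ otherwise. We use variables $x_{jt}\ge0$ for $j\in J_1$ and $t\in\{0,\dots,n,\infty\}$, and the abbreviations
\[
g(t)=\sum_j\sum_{s\le t}x_{js}\Pr[y_j>t-s],\qquad z(t)=\sum_j\sum_{t<s\le n}x_{js}q_j,\qquad \phi(t)=f+z(t).
\]
Thus $g(t)$ is the expected number of non-blocking jobs running in slot $t$, and $\phi(t)$ estimates the number of machines not yet blocked. The linear program is
\begin{equation}\label{eq:lp}
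\sum_tx_{jt}=1\quad(j\in J_1),\qquad\sum_jr_jx_{j\infty}\le\rho,\qquad g(t)\le20\,\phi(t)\quad(t=0,\dots,n).
\end{equation}

\begin{lemma}\label{lem:lp}
The program \eqref{eq:lp} is feasible.
\end{lemma}

\begin{proof}
Let $G$ be the event that $r(U)\le\rho$ and $F+1\le f$, so $\Pr[G]\ge0.49$. Under $\Pi$, let $\tau_j=\lceil S_j/h\rceil$ for $j\in A$, and $\tau_j=\infty$ for $j\in U$. Put $x_{jt}=\Pr[\tau_j=t\mid G]$. The first two constraints clearly hold.

Fix $t\le n$. Let $N_1$ count the jobs of $J_1$ with $\tau_j\le t<\tau_j+y_j$, and let $N_2$ count the blocking jobs of $J_1$ with $\tau_j>t$. Let $\nu_1$ and $\nu_2$ be the corresponding sums of probabilities in Lemma~\ref{lem:mart}. Then $\E[\nu_1\mid G]=g(t)$ and $\E[\nu_2\mid G]\le z(t)+\rho H\le\phi(t)$.

The jobs counted by $N_1$ are running at time $th$, and so are the $N(J_1)-N_2$ blocking jobs of $J_1$ with $\tau_j\le t$. These two sets are disjoint, so $N_1\le F+N_2$. On $G$ we obtain
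\[
\nu_1\le2f+4\nu_2+2(N_2-2\nu_2)^++(\nu_1-2N_1)^+ .
\]
Lemma~\ref{lem:mart} now gives $g(t)\le2f+4\phi(t)+6/0.49\le20\phi(t)$, as $\phi(t)\ge f\ge1$.
\end{proof}

\subsection{Phase 3: Bounding the delays}

\rulebox{\textbf{The list:} Solve \eqref{eq:lp}. For each $j\in J_1$, independently draw a slot $\tau_j$, which equals $t$ with probability $x_{jt}$. List the jobs with a finite slot in order of their slots, followed by all other jobs.}

\begin{proof}[Proof of Theorem~\ref{thm:early}]
Call a job \emph{relevant} if it is listed no later than the last blocking job with a finite slot. With probability at least $0.98-\rho$, all long jobs have finite slots and hence are relevant. It remains to bound the start times of the relevant jobs.

\emph{Unblocked machines.} Let $\hat z(t)$ count the blocking jobs with $t<\tau_j\le n$. This is a sum of independent indicators with mean $z(t)$. For each $k\ge10$, consider the last $t$ with $z(t)\ge2^k$, if there is one. By Chebyshev's inequality, $\hat z(t)<2^{k-1}$ has probability at most $2^{2-k}$. Both $z$ and $\hat z$ are non-increasing. So with probability at least $0.99$ we have $1+\hat z(t)\ge z(t)/1024$ for all $t$.

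Assume this, and assume $F+1\ge f$, which has probability at least $1/2$. A relevant job $j$ is preceded by at most $N(J_1)-\max\{1,\hat z(\tau_j)\}$ blocking jobs. The number of machines not taken by those jobs is therefore at least
\begin{equation}\label{eq:free}
F+\max\{1,\hat z(\tau_j)\}\ge\max\{f,\ z(\tau_j)/2048\}\ge\phi(\tau_j)/2049 .
\end{equation}

\emph{Delays.} Replace the processing time of each blocking job by $\infty$, and that of every other job by $y_jh$. By Fact~\ref{fact:list}, the true start times exceed the new ones by at most $nh=\theta$. We analyze the new schedule and measure time in units of $h$.

For $0\le t<2n$, let $\hat g(t)$ count the jobs with $\tau_j\le t<\tau_j+y_j$. Put $\phi(t)=\phi(n)$ for $t>n$. Since $\hat g(t)\le\hat g(n)$ for $t>n$, we have $\E[\hat g(t)]\le20\phi(t)$ for all $t$. The non-empty sets $I_k=\{t\le n:2^k\le\phi(t)<2^{k+1}\}$ are consecutive intervals, which appear in order of decreasing $k$. Let $t_k=\min I_k$, and define
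\[
P_k=\sum_{t\ge t_k}\hat g(t),\qquad D_k=2049\sum_{k'\ge k}P_{k'}/2^{k'},
\]
where the second sum runs over the non-empty intervals.

We claim that every relevant job $j$ with $\tau_j\in I_k$ starts by time $\tau_j+D_k$. Let $D$ be the bound for the preceding interval, or $0$ if there is none. Suppose that $j$ starts after $t_k+D$. Between $t_k+D$ and $S_j$, all machines process jobs listed before $j$. By \eqref{eq:free}, at least $2^k/2049$ of them process non-blocking jobs. By induction, a non-blocking job $i$ from an earlier interval has at most $(\tau_i+y_i-t_k)^+$ work left at time $t_k+D$. A non-blocking job $i$ with $\tau_i\in I_k$ has work $y_i$. In both cases this is its contribution to $P_k$. So $S_j\le t_k+D+2049P_k/2^k\le\tau_j+D_k$, as claimed.

For each $t$ we have $\sum_{k:\,t_k\le t}2^{-k}\le4/\phi(t)$. Thus $\max_kD_k\le4\cdot2049\sum_t\hat g(t)/\phi(t)$, and the right side has expectation at most $160\cdot2049\,n$. With probability at least $0.99$ it is at most $3.3\cdot10^7n$. Then all relevant jobs start by time $4\cdot10^7\,\theta$ in the true schedule. All events we assumed hold together with probability at least $0.5-0.01-0.01-0.02-\rho\ge0.45$.
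\end{proof}

\subsection{Putting all phases together}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Scale so that $\E[W]=m$, and use the list of Theorem~\ref{thm:early} with $\theta=10^{-8}$ and $\ell=1-\theta/2$. Let $c_0=\kappa\theta/48$, and choose $m_0$ so that $(2\sqrt m+8)/m\le c_0$ for all $m\ge m_0$. We prove the theorem for $c=\min\{c_0,1/m_0\}$.

By Fact~\ref{fact:list}, any list works if $m<m_0$ or if $1+\E[X_{\max}]\le(2-c_0)\OPT$. Assume that neither holds. Both $1$ and $\E[X_{\max}]$ are at most $\OPT$, so both exceed $(1-c_0)\OPT$. In particular, $\OPT\le2$. Let $\Pi$ be a policy whose makespan $C$ satisfies $\E[C]\le\OPT+c_0$. The non-negative variables $C-W/m$ and $C-X_{\max}$ then have expectation at most $3c_0$ each.

Next we show that $W/m$ is concentrated. We have $\Pr[X_{\max}\le4]\ge1/2$, and
\[
X_{\max}\ge\sum\nolimits_jX_j\one[X_j>4,\ X_i\le4\text{ for all }i\ne j].
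\]
Hence $\sum_j\E[X_j\one[X_j>4]]\le2\E[X_{\max}]\le4$. The remaining part of $W$ has variance at most $4m$. So $\E|W/m-1|\le(2\sqrt m+8)/m\le c_0$. It follows that $\E|C-1|\le4c_0$ and $\E|X_{\max}-1|\le7c_0$.

By Markov's inequality, with probability at least $1-\kappa$ all of $W/m$, $C$ and $X_{\max}$ are within $\theta/4$ of $1$. In that event $\Pi$ starts every long job before time $C-\ell<\theta$, so Theorem~\ref{thm:early} applies. With probability at least $0.4$, our list starts all long jobs by time $0.4$, and $W/m$ and $X_{\max}$ are both at least $1-\theta/4$. Its makespan is then at most
\[
\max\{0.4+X_{\max},\ W/m+\ell\}\le W/m+X_{\max}-\theta/4 .
\]
The makespan never exceeds $W/m+X_{\max}$. Its expectation is therefore at most $2\OPT-\theta/10\le(2-c_0)\OPT$.
\end{proof}

\section{Conclusion}

Knowing the distributions allows a polynomial-time policy to beat Graham's factor $2$ on every instance, and to come arbitrarily close to the optimum when the spread is bounded. The spread is used only to reduce the problem to constantly many rounds. Without it, a job may complete almost instantly or block its machine for a long time. An optimal policy can then make arbitrarily many dependent decisions within one round, and we do not know how to stratify them. A PTAS for arbitrary distributions, or a proof that none exists, is the main open question. A substantially larger constant $c$ and a practical running time would also be of interest.

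\appendix
\section{Omitted Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:execute}]
Tiny jobs complete within the round in which they start, and the observations needed by the round policy are available at the beginning of each round. So the execution is feasible and non-anticipatory. The medium jobs are finished at a time $t_0$ with $\E[t_0]\le2\eps$. In the analysis we let the round policy continue virtually after a switch, so that $\Phi$ is always defined.

First suppose $\Phi<T$. Then no round is overloaded, and all big jobs complete within the first $k=\lceil\Phi/\delta\rceil\le K$ rounds. These rounds contain $mk-\sum_sL_s\ge mw/\delta$ unreserved pairs of a machine and a round. Each pair processes at least $\delta$ units of tiny work, as long as any is left. So at most $(W_{\rm tiny}-mw)^+$ units remain after these rounds, and all machines are available for them. The makespan is at most
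\[
t_0+(1+\eps)\bigl(\Phi+(W_{\rm tiny}/m-w)^++3\delta\bigr).
\]

Now let $\mathcal E$ be the event $\Phi=T$, so $\Pr[\mathcal E]=O(1/T)$. The switch happens by time $t_0+(1+\eps)T$. The last job $j$ to complete starts at most $(W-X_j)/m$ after the switch. On $\mathcal E$, the makespan is therefore at most
\[
t_0+(1+\eps)\Phi+X_{\max}+(W-X_{\max})/m .
\]
By \eqref{eq:horizon},
\[
\E[X_{\max}\one_{\mathcal E}]\le T'\Pr[\mathcal E]+\E[(X_{\max}-T')^+]\le\E[(X_{\max}-T)^+]+O(\eps).
\]
Further, $W-X_{\max}\le W'+W''$, where
\[
W'=\sum\nolimits_j\min\{X_j,T'\},\qquad W''=\sum\nolimits_jX_j\one[\max\nolimits_{i\ne j}X_i>T'] .
\]
By independence, $\E[W'']\le m\Pr[X_{\max}>T']\le m/T'\le\eps m$. Also $\E[(W'/m)^2]\le1+T'/m\le2T'$. Cauchy--Schwarz then gives $\E[W'\one_{\mathcal E}]/m\le\sqrt{2T'\Pr[\mathcal E]}=O(\eps)$. Adding the two cases and using \eqref{eq:tiny} proves the lemma.
\end{proof}

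\begin{proof}[Proof of Lemma~\ref{lem:mart}]
Fix the policy's random bits, and reveal the processing times in the order in which the jobs start. The next job and its designated event are determined by the values revealed earlier, and its processing time is independent of them. The indicator $I$ of an event of probability $\pi$ satisfies
\[
\E[e^{-I}]=1-(1-1/e)\pi\le e^{-\pi/2},\qquad\E[e^{I/2}]=1+(\sqrt e-1)\pi\le e^{\pi}.
\]
By iterated conditioning, $\E[e^{\nu/2-N}]\le1$ and $\E[e^{N/2-\nu}]\le1$. The first claim follows from Markov's inequality and $e^{-5}<0.01$. The other two follow from $x^+\le e^x$.
\end{proof}

\end{document}
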